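\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Prob}{P}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}[1]{\|#1\|_{\square}}

\title{Sequential Monte Carlo at the Optimal Rate\\ with Balanced Resampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
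Sequential Monte Carlo (SMC) with $N$ particles normally has mean squared error of order $N^{-1}$. Sorting and quasi-random numbers improve this rate, but the improvements proved so far fade as the dimension grows. This paper constructs an unbiased SMC algorithm, with equal weights after resampling, whose mean squared error for smooth models is $N^{-2}$ up to logarithmic factors in every fixed dimension. Each step takes $N$ simulations and nearly linear time. A second algorithm, with unequal weights, attains $N^{-1-2s/D}$ up to a logarithm for models on a cube with $s$ derivatives in $D$ state and noise variables. Each exponent is optimal, among all randomized algorithms, over a corresponding class of models. For mixing models the errors are uniform in time, and the cost of estimating the likelihood of $T$ observations falls from $T^2$ to about $T^{3/2}$ and $T^{1+D/(D+2s)}$, respectively.
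\end{abstract}

\noindent\emph{MSC:} Primary 65C05; secondary 11K38, 60J05.\\
\emph{Keywords:} resampling, Sequential Monte Carlo, quasi-Monte Carlo, discrepancy.

\section{Introduction}

Sequential Monte Carlo (SMC) began as a device for simulating polymers \cite{HM} and, under the name of the particle filter \cite{GSS}, became a routine method of Bayesian computation. Its task is to estimate
\[
Z=\E\Big[\prod_{t=0}^{T-1}G_t(X_t)\,f(X_T)\Big]
\]
for a Markov chain $(X_t)$, nonnegative functions $G_t$, and a test function $f$. Likelihoods, filtering expectations, and rare event probabilities are all obtained from such integrals. With $N$ particles, the classical algorithms have mean squared error (MSE) of order $N^{-1}$ \cite{DM}.

One way to lower the error is to resample more carefully. Webber \cite{W} represented the schemes with conditionally independent draws by resampling matrices and found the one with least variance for a given test function. In that analysis, resampling affects only the constant in front of $N^{-1}$, because independent initialization and mutation already contribute errors of this order. A better rate requires the mutations to be coordinated as well.

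Array-RQMC \cite{LLT} and sequential quasi-Monte Carlo \cite{GC} coordinate them by sorting the particles and matching them to a low-discrepancy point set. For a one-dimensional chain, \cite{LLT} gives conditions for variance $O(N^{-3/2})$. In dimension $d>1$, Gerber and Chopin \cite{GC} proved MSE $o(N^{-1})$, and Li, Wang, Deng, and Liu \cite{LWDL} obtained $O(N^{-1-4/(d(d+4))})$ with a particular point set. Recent accounts of the theory appear in \cite{HO,DDPZ}. Even the resampling step alone has been limited to $N^{-1-2/d}$, whether it uses Hilbert sorting \cite{GCW,LWDL} or optimal transport \cite{LML}. By contrast, quasi-Monte Carlo for a single integral achieves $N^{-2}$ up to logarithms in every dimension. The question addressed here is whether SMC can do equally well.

Section \ref{sec:frame} shows that it can. Let $D$ be the number of state and noise variables in one transition. The \emph{balanced} algorithm constructed there is exactly unbiased, needs no tuning, and uses $O(N\log^D N)$ expected operations per step. Its root mean squared error is $O(N^{-1}\log^D N)$ for a class of models that includes those of bounded Hardy--Krause variation. Without any smoothness, the error is $o(N^{-1/2})$ in probability under the moment conditions of the usual central limit theorem. The main idea is to generate the noise one binary digit at a time and to treat each digit as a resampling step.

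Section \ref{sec:rates} determines how small the error can be. It proves rates for smooth models on $\R^d$, gives a second algorithm that exploits any number of derivatives, and supplies lower bounds that match up to logarithms. It then shows that, under a standard mixing condition, the rates hold uniformly in time and reduce the cost of likelihood estimation. To the author's knowledge, these are the first unbiased SMC algorithms of nearly linear cost with a proven exponent that beats Monte Carlo by an amount independent of the dimension.

The construction draws on discrepancy theory. Balancing vectors by a walk that preserves a Gaussian law, and repeating the walk on skipped vectors, is due to Liu, Sah, and Sawhney \cite{LSS}; see also \cite{ALS,AA}, and \cite{SV} for a related use of Metropolis steps. Moving probability within pairs comes from pivotal sampling \cite{DT98,Sr}, which was brought to SMC in \cite{GCW}. Bansal and Jiang \cite{BJ} balanced dyadic boxes to combine the guarantees of Monte Carlo and quasi-Monte Carlo; related ideas appear in \cite{ABN,DwM,HSSZ}. The thinning methods of \cite{BJ,DwM} start from about $N^2$ candidates to produce $N$ points, which would cancel the gain in an SMC step. That overhead was removed for integration on the cube in \cite{EJJ}, but an SMC step must sample from the product of the noise law and an arbitrary weighted cloud. Kernel herding \cite{LLB} and recombination \cite{LL12,LL16} have also been used to build accurate filters, though not unbiased ones.

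The longer proofs are collected in the appendix.

\section{Balanced resampling framework}\label{sec:frame}

This section builds the main algorithm. Section \ref{sec:overview} merges resampling and mutation into a single sampling rule. Section \ref{sec:rule} defines the balanced rule. Section \ref{sec:thms} states its guarantees, and Section \ref{sec:mart} carries them from one step to the whole algorithm.

\subsection{Overview of SMC with a sampling rule}\label{sec:overview}

The chain takes values in a Borel set $E\subseteq\R^d$ and is specified by its simulator:
\[
X_{-1}=x_*,\qquad X_t=\Phi_t(X_{t-1},U_t),\quad t\ge0 .
\]
Here $x_*\in E$ is fixed, and the $U_t$ are independent with the uniform law $\lambda$ on $\U=(0,1)^k$. Put $D=d+k$. Weights that depend on two consecutive states can be handled by enlarging the state.

A \emph{sampling rule} takes a finitely supported probability measure $\mu$ on $E$ and returns a random finitely supported probability measure $S$ on $E\times\U$ such that
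\[
\E[S(F)]=(\mu\otimes\lambda)(F)\qquad\text{for all measurable }F\ge0 .
\]

\begin{definition}[SMC with a sampling rule]\label{def:smc}
Start from $\mu_{-1}=\delta_{x_*}$ and $\bar w_{-1}=1$. For $t=0,\dots,T$:
\begin{enumerate}
\item Sampling: apply the rule to $\mu_{t-1}$ to obtain $S_t=\sum_j a_j\delta_{(\hat x_j,u_j)}$.
\item Simulation: set $\xi_t^j=\Phi_t(\hat x_j,u_j)$.
\item Reweighting, if $t<T$: set $\bar w_t=\bar w_{t-1}\sum_j a_jG_t(\xi_t^j)$, and let $\mu_t$ be the probability measure proportional to $\sum_j a_jG_t(\xi_t^j)\delta_{\xi_t^j}$. If this measure vanishes, set $\mu_t=\delta_{x_*}$.
\end{enumerate}
Using the last sample, return $\hat\pi_T(f)=\sum_j a_jf(\xi_T^j)$ and $\hat Z=\bar w_{T-1}\hat\pi_T(f)$.
\end{definition}

\begin{example}[Multinomial resampling]
The standard particle filter takes $S$ to be the empirical measure of $N$ independent draws from $\mu\otimes\lambda$. For this rule, $\Var[S(F)]=N^{-1}\Var_{\mu\otimes\lambda}[F]$.
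\end{example}

\subsection{Extending resampling to the noise}\label{sec:rule}

The basic operation rounds probabilities to zeros and ones while nearly preserving a vector of totals.

\begin{definition}[Balanced rounding]\label{def:round}
The input is $p\in[0,1]^n$, together with feature vectors $\varphi_1,\dots,\varphi_n$ of Euclidean norm at most one. Set $y=p$. While at least two entries of $y$ lie in $(0,1)$, perform the following \emph{sweep}.
\begin{enumerate}
\item Pair off these fractional entries in order of index, leaving out at most one. Draw a fresh standard Gaussian vector $\zeta$ in the feature space.
\item For each pair $(i,j)$ in turn, put
\[
\delta=\min\{y_i,1-y_i,y_j,1-y_j\},\qquad v=\delta(\varphi_i-\varphi_j).
\]
Draw $\sigma\in\{-1,0,1\}$, where each of the two values $\sigma=\pm1$ has probability
\[
\tfrac1{12}\min\big\{1,\exp\big(-\sigma\langle\zeta,v\rangle-|v|^2/2\big)\big\}.
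\]
Replace $(\zeta,y_i,y_j)$ by $(\zeta+\sigma v,\ y_i+\sigma\delta,\ y_j-\sigma\delta)$.
\end{enumerate}
If one fractional entry $y_i$ remains, replace it by a Bernoulli$(y_i)$ variable. Return $Y=y$.
\end{definition}

Operations are counted in exact real arithmetic, with uniform and Gaussian random numbers at unit cost.

\begin{lem}\label{lem:round}
Balanced rounding terminates almost surely and returns $Y\in\{0,1\}^n$ with $\E Y=p$. If $\sum_ip_i$ is an integer, then $\sum_iY_i=\sum_ip_i$. For all $r\in\R^n$ and all $c$ in the feature space,
\begin{align}
\Var\Big[\sum_i r_iY_i\Big]&\le3\sum_ip_i(1-p_i)r_i^2,\label{eq:robust}\\
\Var\Big[\sum_i\langle c,\varphi_i\rangle Y_i\Big]&\le250(1+\log n)|c|^2.\label{eq:balance}
\end{align}
If each $\varphi_i$ has at most $q$ nonzero entries, the expected cost is $O(nq)$.
\end{lem}

The features used below record membership in boxes. Fix $N\ge2$, and put
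\[
L=\lceil\log_2N\rceil,\qquad \ell=L+1 .
\]
Given $n\le N$ points $z_1,\dots,z_n\in\R^m$, replace each coordinate by its rank in $\{0,\dots,n-1\}$, breaking ties by index. A \emph{rank box} is a product of $m$ dyadic blocks $\{a2^b,\dots,(a+1)2^b-1\}$, $0\le b\le L$. Each point lies in exactly $\ell^m$ rank boxes. Let $\varphi_i$ have one entry for each nonempty rank box, equal to $\ell^{-m/2}$ if the box contains point $i$ and zero otherwise. Balanced rounding with these features will be called \emph{box rounding} at the points $z_i$.

\begin{definition}[Balanced rule]\label{def:rule}
Let $\mu=\sum_iW_i\delta_{x_i}$ have at most $N$ atoms.
\begin{enumerate}
\item Resampling: apply box rounding to $p_i=NW_i-\lfloor NW_i\rfloor$ at the points $x_i$. Make $\lfloor NW_i\rfloor+Y_i$ copies of $x_i$, and call the resulting points $\hat x_1,\dots,\hat x_N$.
\item Mutation: for $b=1,\dots,k$, generate the $b$th noise coordinates as follows. Put $z_j=(\hat x_j,u_j^1,\dots,u_j^{b-1})$ and $I_j=(0,1)$.
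\begin{enumerate}
\item Repeat $L$ times: group the particles by their current interval $I_j$. Independently in each group, apply box rounding to $p_j=\frac12$ at the points $z_j$. Replace $I_j$ by its left half if $Y_j=0$ and by its right half if $Y_j=1$.
\item Draw each $u_j^b$ independently and uniformly from $I_j$.
\end{enumerate}
\item Return $S=\frac1N\sum_{j=1}^N\delta_{(\hat x_j,u_j)}$.
\end{enumerate}
\end{definition}

Each halving divides a group into two parts that look alike to every box. Consequently, the particles whose noise falls in a given interval form a representative subsample of the entire population. The rule never evaluates $\Phi_t$, $G_t$, or $f$.

\subsection{Unbiasedness, variance, and convergence}\label{sec:thms}

Regularity will be measured by the following norm. A \emph{box} is a product of intervals, which may be open, closed, half-open, degenerate, or unbounded.

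\begin{definition}[Box norm]
A \emph{unit step function} is a finite sum $\sum_Qc_Q\one_Q$ over disjoint boxes, with $\sum_Qc_Q^2\le1$. For a function $g$ on a subset of $\R^m$, let $\bn g$ be the infimum of the total mass of $\nu$ over all pointwise representations
\[
g(z)=\int g_\theta(z)\,\nu(d\theta),
\]
where $\nu$ is a finite positive measure and $(g_\theta)$ is a jointly measurable family of unit step functions.
\end{definition}

\begin{example}[Bounded variation]\label{ex:hk}
If $g(z)=\nu([0,z])$ on $[0,1]^m$ for a signed measure $\nu$, then $g$ is a mixture of signed indicators of orthants, and $\bn g\le|\nu|([0,1]^m)$. Every right-continuous function of bounded Hardy--Krause variation has this form \cite{AD}. In particular, if $g$ has continuous derivatives up to order $m$, the fundamental theorem of calculus in each variable gives
\[
\bn g\le\sum_{A\subseteq\{1,\dots,m\}}\sup|\partial_Ag|,\qquad \partial_A=\prod_{b\in A}\partial_b .
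\]
\end{example}

The central result concerns one step. It holds for every input, however uneven the weights or irregular the particle cloud. Write
\[
\Lambda_N=(1200\,k\,2^D)^{1/2}\,\ell^D .
\]

\begin{thm}\label{thm:step}
The balanced rule is a sampling rule. It returns exactly $N$ pairs, and each $u_j$ is uniform on $\U$ conditionally on $\hat x_1,\dots,\hat x_N$. Its expected cost is $O(N\log^DN)$, with a constant depending only on $D$. For every $F\in L^2(\mu\otimes\lambda)$,
\begin{equation}\label{eq:step}
\Var[S(F)]\le\min\Big\{\frac{3}{N}\Var_{\mu\otimes\lambda}[F],\ \frac{\Lambda_N^2}{N^2}\bn F^2\Big\}.
\end{equation}
\end{thm}

The first bound says that a balanced step never has more than three times the variance of a multinomial step. The second is the quasi-Monte Carlo rate.

To pass to the full algorithm, assume $\E[\prod_{t<T}G_t(X_t)|f(X_T)|]<\infty$. Define, backward in time,
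\begin{equation}\label{eq:back}
\psi_T=f,\qquad F_t=\psi_t\circ\Phi_t,\qquad h_{t-1}(x)=\int_\U F_t(x,u)\,du,\qquad\psi_{t-1}=G_{t-1}h_{t-1}.
\end{equation}
The recursion ends with $h_{-1}(x_*)=Z$. An integral that does not converge absolutely is set to zero. Also define
\[
\Gamma_t(F)=\E\Big[\prod_{r<t}G_r(X_r)\,F(X_{t-1},U_t)\Big],\qquad B_t=\prod_{r<t}\sup G_r .
\]

\begin{thm}\label{thm:smc}
\begin{enumerate}[label=(\alph*)]
\item For every sampling rule, $\E\hat Z=Z$.
\item If the $G_t$ are bounded and the balanced rule is used, then for any functions $g_t$ of finite box norm,
\[
\Var[\hat Z]\le\sum_{t=0}^T\Big(\frac{2B_t^2\Lambda_N^2}{N^2}\bn{g_t}^2+\frac{6B_t}{N}\,\Gamma_t\big(|F_t-g_t|^2\big)\Big).
\]
In particular, $\Var[\hat Z]=O(N^{-2}\log^{2D}N)$ if every $F_t$ has finite box norm.
\item If $\Gamma_t(1)$ and $\Gamma_t(F_t^2)$ are finite for $0\le t\le T$ and the balanced rule is used, then $\sqrt N(\hat Z-Z)\to0$ in probability.
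\end{enumerate}
\end{thm}

\begin{remark}
Part (c) assumes neither boundedness nor continuity. Its hypotheses are the moment conditions for multinomial resampling in \cite[Theorem 3.2]{W}. The initialization, resampling, and mutation terms of the asymptotic variance in that theorem all disappear under the balanced rule.
\end{remark}

\subsection{Martingale analysis}\label{sec:mart}

The proof of Theorem \ref{thm:smc} uses the usual SMC martingale \cite{DM,W}. Let $\mathcal F_t$ be generated by $S_0,\dots,S_t$.

\begin{proof}[Proof of Theorem \ref{thm:smc}]
Definition \ref{def:smc} gives $\bar w_t\mu_t(h)=\bar w_{t-1}S_t((G_th)\circ\Phi_t)$ for any $h$. Induction on $t$ therefore yields
\begin{equation}\label{eq:mean}
\E\big[\bar w_{t-1}(\mu_{t-1}\otimes\lambda)(F)\big]=\Gamma_t(F),\qquad F\ge0 .
\end{equation}
Applied with $|f|$ in place of $f$ in \eqref{eq:back}, this shows that the integrals defining $h_{t-1}$ converge absolutely at every particle of positive weight, almost surely, and that the variables
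\[
M_{-1}=Z,\qquad M_t=\bar w_{t-1}S_t(F_t),\quad 0\le t\le T,
\]
are integrable. Since $M_{t-1}=\bar w_{t-1}(\mu_{t-1}\otimes\lambda)(F_t)$, they form a martingale with $M_T=\hat Z$. This proves (a), and it gives
\begin{equation}\label{eq:condvar}
\Var[M_t\mid\mathcal F_{t-1}]=\bar w_{t-1}^2\Var[S_t(F_t)\mid\mathcal F_{t-1}].
\end{equation}

Apply the second bound in \eqref{eq:step} to $g_t$ and the first to $F_t-g_t$. Then \eqref{eq:condvar} is at most
\begin{equation}\label{eq:split}
\frac{2\bar w_{t-1}^2\Lambda_N^2}{N^2}\bn{g_t}^2+\frac{6\bar w_{t-1}}{N}\cdot\bar w_{t-1}(\mu_{t-1}\otimes\lambda)\big(|F_t-g_t|^2\big).
\end{equation}
Part (b) follows from $\bar w_{t-1}\le B_t$ and \eqref{eq:mean}.

For (c), finite linear combinations of box indicators are dense in $L^2(\Gamma_t)$, so $g_t$ can be chosen independently of $N$ with $\Gamma_t(|F_t-g_t|^2)$ as small as desired. By \eqref{eq:mean}, $\bar w_{t-1}$ is bounded in probability, and the factor after the dot in \eqref{eq:split} has arbitrarily small mean. Since $\Lambda_N^2/N\to0$, it follows that $N\Var[M_t\mid\mathcal F_{t-1}]\to0$ in probability. The conditional Chebyshev inequality gives $\sqrt N(M_t-M_{t-1})\to0$ in probability for each $t$.
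\end{proof}

\section{Optimal rates for SMC error}\label{sec:rates}

Section \ref{sec:barrier} explains why resampling matrices do not suffice. Sections \ref{sec:smooth} and \ref{sec:unequal} give rates under direct smoothness assumptions on the model. Section \ref{sec:lower} shows that the exponents cannot be improved. Section \ref{sec:long} treats long time horizons.

\subsection{Limits of matrix resampling}\label{sec:barrier}

A complete matrix scheme with fixed population \cite{W} draws $\hat x_1,\dots,\hat x_N$ independently, with $\Prob\{\hat x_j=x_i\}=P_{ij}$ and $\sum_jP_{ij}=NW_i$. Li et al.\ \cite{LWDL} proved that sorted stratified schemes cannot beat $N^{-1-2/d}$ over Lipschitz functions. The same obstruction applies to all these matrix schemes, even for linear functions.

\begin{prop}\label{prop:barrier}
Suppose the points $x_i$ are at mutual distance at least $\rho$, and let $p_i=NW_i-\lfloor NW_i\rfloor$. Every complete matrix scheme with fixed population satisfies
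\[
\E\Big|\frac1N\sum_j\hat x_j-\sum_iW_ix_i\Big|^2\ge\frac{\rho^2}{2N^2}\sum_ip_i(1-p_i).
\]
\end{prop}

\begin{proof}
By independence, $N^2$ times the left side equals
\[
\frac12\sum_j\sum_{i\ne i'}P_{ij}P_{i'j}|x_i-x_{i'}|^2\ge\frac{\rho^2}2\sum_i\sum_jP_{ij}(1-P_{ij}).
\]
The last inner sum is the variance of the number of copies of $x_i$. An integer-valued variable with mean $NW_i$ has variance at least $p_i(1-p_i)$.
\end{proof}

For $N$ grid points in $[0,1]^d$, with a fixed proportion of the $p_i$ in $[\frac14,\frac34]$, this bound is of order $N^{-1-2/d}$. On the same input, balanced resampling has error $N^{-2}$ up to logarithms. For $d>2$, dependence between the draws is therefore necessary to reach that rate.

\subsection{Smooth models}\label{sec:smooth}

The next assumption permits unbounded states, noise, and test functions.

\begin{assumption}\label{as:smooth}
The state space is $\R^d$, and $\Phi_t(x,u)=\Psi_t(x,q_t(u))$, where $q_t$ applies a nondecreasing function to each coordinate. The noise $\eta_t=q_t(U_t)$ satisfies $\E e^{c|\eta_t|}<\infty$ for some $c>0$. The functions $\Psi_t$, $G_t$, and $f$ are of class $C^s$ for an integer $s\ge1$. They and their derivatives up to order $s$ grow at most polynomially, and each $G_t$ is bounded.
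\end{assumption}

\begin{thm}\label{thm:smooth}
Under Assumption \ref{as:smooth}, there are constants $C$ and $\gamma$ such that the balanced rule gives
\[
\Var[\hat Z]\le C(\log N)^\gamma\,N^{-1-\min\{1,\,2s/D\}},\qquad N\ge2 .
\]
In particular, the MSE is $N^{-2}$ up to logarithms when $s\ge D/2$.
\end{thm}

The algorithm does not need to know $s$. For $s=1$ and $k=d$, the exponent is $1+1/d$, which already exceeds the exponent $1+4/(d(d+4))$ of \cite{LWDL}.

\begin{example}[Gaussian noise]
Let $X_t=A_t(X_{t-1})+\Sigma_t(X_{t-1})\eta_t$, with Gaussian $\eta_t$ and polynomial $A_t$ and $\Sigma_t$. Suppose a polynomial function of $X_t$ is observed with nondegenerate Gaussian error, and let $f$ be a polynomial. Assumption \ref{as:smooth} then holds for every $s$. Thus linear Gaussian models and Euler discretizations of polynomial diffusions have MSE $N^{-2}$ up to logarithms in every dimension.
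\end{example}

\begin{remark}
Write $Z(f)$ and $\hat Z(f)$ to display the test function, and suppose $Z(1)>0$. The normalized target is $\pi_T(f)=Z(f)/Z(1)$. When $\hat Z(1)>0$,
\[
\hat\pi_T(f)-\pi_T(f)=\hat Z(f-\pi_T(f))/\hat Z(1),
\]
so normalized estimates inherit the rates above in probability.
\end{remark}

\subsection{Unequal weights}\label{sec:unequal}

The bound in Theorem \ref{thm:smooth} stops improving at $s=D/2$. On a cube, further derivatives can be exploited by allowing unequal weights. The noise is again revealed digit by digit, but rounding is replaced by local moment matching. This step is the recombination of Litterer and Lyons \cite{LL12}, randomized as in the flight phase of the cube method \cite{DT04}.

Let $E=[0,1]^d$, and fix an integer $s\ge1$. Let $K$ be the dimension of the space of polynomials in $D$ variables of degree less than $s$. Choose the integer $J\ge0$ with $2^{JD}\le N<2^{(J+1)D}$, and partition $E\times\U$ into cubes of side $2^{-J}$. A \emph{cell particle} $(a,x,C)$ stands for the measure $a\,\delta_x\otimes\mathrm{Unif}(C)$, where $C\subseteq\U$ is a dyadic box.

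\begin{definition}[Moment rule]\label{def:moment}
Let $\mu=\sum_iW_i\delta_{x_i}$ have at most $2KN$ atoms. Split each $(W_i,x_i,\U)$ into $\lceil NW_i\rceil$ copies of equal weight. For $r=0,\dots,ksJ$:
\begin{enumerate}
\item If $r\ge1$, halve every cell, cycling through the $k$ coordinates as $r$ increases. Each particle becomes two particles of half the weight.
\item Sort the particles into bins. If $r<kJ$, a bin consists of the particles with the same cell and with $x$ in the same cube of side $2^{-J}$. Otherwise it consists of those with $\{x\}\times C$ in the same cube of the partition.
\item Within each bin, fill groups in turn, closing a group once its weight reaches $1/N$.
\item Treat the groups independently. While a group has more than $K$ positive weights, choose $K+1$ of them and a nonzero direction of change that preserves the integrals of all polynomials of degree less than $s$. Move forward or backward in that direction until a weight vanishes, choosing the probabilities so that the mean displacement is zero. Discard particles of weight zero.
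\end{enumerate}
Finally, draw $u_j$ independently and uniformly from each remaining cell $C_j$, and return $S=\sum_ja_j\delta_{(x_j,u_j)}$.
\end{definition}

Let $\|F\|_{C^s}$ be the largest supremum of a partial derivative of order at most $s$, including order zero.

\begin{thm}\label{thm:moment}
The moment rule is a sampling rule with at most $2KN$ atoms and cost $O(N\log N)$. For $F\in C^s([0,1]^D)$,
\[
\Var[S(F)]\le C(\log N)\,N^{-1-2s/D}\,\|F\|_{C^s}^2 .
\]
The constants depend only on $s$ and $D$. If $\Phi_t$, $G_t$, and $f$ are of class $C^s$ on the closed cubes, then $\hat Z$ is unbiased with variance $O(N^{-1-2s/D}\log N)$.
\end{thm}

\subsection{The lowest possible error}\label{sec:lower}

SMC contains ordinary integration as a special case, so Bakhvalov's argument \cite{B} gives lower bounds.

\begin{thm}\label{thm:lower}
Let $E=[0,1]^d$ and $T=1$. Consider any algorithm, possibly randomized, adaptive, and biased, that learns about the model only through $n$ evaluations of $\Phi_t$, $G_t$, and $f$.
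\begin{enumerate}[label=(\alph*)]
\item Its MSE is at least $1/(8n^2)$ for some model with $G_0=1$, $\bn{F_0}\le1$, and $\bn{F_1}\le1$.
\item If $k\ge d$, its MSE is at least $c\,n^{-1-2s/D}$ for some model in which $\Phi_t$, $G_0$, and $f$ have $C^s$ norm at most one. The constant $c>0$ depends only on $s$ and $D$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $G_0=1$, and let $\sigma_j$ be independent fair signs.

For (a), take $\Phi_0=x_*$ and $\Phi_1(x,u)=(u^1,0,\dots,0)$. Divide $[0,1]$ into $2n$ equal intervals, and let $f(y)=(2n)^{-1/2}\sigma_j$ when $y^1$ lies in the $j$th interval. Then $F_1$ is a unit step function, and $F_0$ is the constant $Z=(2n)^{-3/2}\sum_j\sigma_j$. Each evaluation reveals at most one sign. Given everything the algorithm has seen, $Z$ therefore has variance at least $n(2n)^{-3}$. This bounds the MSE averaged over the signs, and hence the MSE for some choice of signs.

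For (b), take $\Phi_0(x,u)=(u^1,\dots,u^d)$, $\Phi_1=(\chi,0,\dots,0)$, and $f(y)=y^1$, so that $Z=\int_{[0,1]^D}\chi$. Let $\beta\ge0$ be a nonzero smooth function supported in $(0,1)^D$ with $\|\beta\|_{C^s}\le\frac12$. With $M=\lceil(2n)^{1/D}\rceil$, put
\[
\chi(z)=\tfrac12+M^{-s}\sum_{j\in\{0,\dots,M-1\}^D}\sigma_j\,\beta(Mz-j).
\]
At least $n$ signs stay hidden, which leaves a conditional variance of at least $nM^{-2s-2D}(\int\beta)^2$.
\end{proof}

Both rules use $O(N)$ evaluations and nearly linear time per step. Up to logarithms, Theorem \ref{thm:smc}(b) is thus optimal over models of bounded box norm. When $k\ge d$, Theorem \ref{thm:moment} is optimal for every $s$. The models in (b) extend smoothly to $\R^D$, so Theorem \ref{thm:smooth} is then also optimal for $s\le D/2$.

\subsection{Long time horizons}\label{sec:long}

The constants above may grow exponentially with $T$. The standard strong mixing condition \cite{DG,DM} removes this growth.

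\begin{assumption}\label{as:mix}
For $t\ge1$, the transition from $X_{t-1}$ to $X_t$ has a density $m_t(x,y)$ with respect to a probability measure $\nu_t(dy)$. There is a constant $\kappa$ such that all the functions $m_t$ and $G_t$ take values in $[\kappa^{-1},\kappa]$.
\end{assumption}

Regularity is needed only for the one-step functions
\[
H_{t,y}(x,u)=G_t(\Phi_t(x,u))\,m_{t+1}(\Phi_t(x,u),y).
\]

\begin{thm}\label{thm:long}
Let Assumption \ref{as:mix} hold, and let $f$ be bounded. Suppose that, for every input it accepts, the sampling rule satisfies $\Var[S(F)]\le\varepsilon^2$ whenever $F$ is one of the functions $H_{t,y}$ or $f\circ\Phi_t$. Then for every $T$,
\begin{align*}
\big(\E|\hat\pi_T(f)-\pi_T(f)|^2\big)^{1/2}&\le\varepsilon\,(1+\kappa^4\osc f),\\
\Var\big[\hat Z(1)/Z(1)\big]&\le(1+\kappa^4\varepsilon^2)^T-1,
\end{align*}
where $\osc f=\sup f-\inf f$. If these functions have box norm at most $V$, the balanced rule gives $\varepsilon=V\Lambda_N/N$. If they have $C^s$ norm at most $V$ on $[0,1]^D$, the moment rule gives $\varepsilon=CV(\log N)^{1/2}N^{-1/2-s/D}$.
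\end{thm}

\begin{example}[Likelihood estimation]
Let $E=[0,1]^d$. Suppose the initial density, the transition densities, the functions $G_t$, and $f$ have uniformly bounded $C^s$ norms, with the densities and the $G_t$ uniformly bounded below. Simulate by inverting the successive conditional distribution functions, so that $k=d$. By the implicit function theorem, the $\Phi_t$ have uniformly bounded $C^s$ norms. Theorem \ref{thm:long} then applies to the moment rule, and by Example \ref{ex:hk} it applies to the balanced rule when $s\ge D$.

Particle MCMC \cite{ADH} calls for an unbiased likelihood estimate of bounded relative variance. The standard filter achieves this with $N$ proportional to $T$ \cite{CDG,BDD}, at total cost of order $T^2$. By Theorem \ref{thm:long}, it suffices that $\varepsilon^2\le1/T$. The total cost becomes
\[
O\big(T^{3/2}\log^{2D}T\big)\ \text{ for the balanced rule},\qquad
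O\big(T^{1+D/(D+2s)}\log^2T\big)\ \text{ for the moment rule}.
\]
If the model has uniform bounds at every order $s$, the cost is $O(T^{1+\delta})$ for every $\delta>0$.
\end{example}

\section{Conclusion}

Over the model classes considered here, a Feynman--Kac integral can be estimated at the same rate as one ordinary integral in the variables of a single transition. This rate is attainable with nonnegative weights, exact unbiasedness, and nearly linear work. The analysis suggests two principles for resampling:
\begin{enumerate}
\item The draws should be dependent, so that many totals can be balanced together. Matrix schemes meet a barrier that depends on the dimension, even for linear functions.
\item The same care should be applied to the noise. Once each random digit is treated as a resampling step, initialization and mutation no longer impose the Monte Carlo rate.
\end{enumerate}

The results concern fixed dimension. The constants and logarithmic factors grow at least exponentially with $D$, so the gains may require large $N$, and no numerical comparison has been attempted. The bounds also say nothing about the rate of Hilbert-sorted algorithms themselves. Reducing the logarithmic factors and weakening Assumption \ref{as:mix} remain open problems.

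\section{Appendix}

\subsection{Proof of Lemma \ref{lem:round}}

\emph{One sweep.} Condition on the value of $y$ at the start of a sweep. The pairs are disjoint, so the pairs $(i_m,j_m)$, step sizes $\delta_m$, and vectors $v_m$, $1\le m\le R$, are then fixed. Moreover $|v_m|\le1$, because $\delta_m\le\frac12$. Let $\zeta_0,\dots,\zeta_R$ be the successive values of $\zeta$, and let $\sigma_m$ be the $m$th sign.

If $\zeta_{m-1}$ has the standard Gaussian density $\phi$, then for $\sigma=\pm1$,
\[
\Prob\{\zeta_{m-1}\in dz,\ \sigma_m=\sigma\}=\tfrac1{12}\min\{\phi(z),\phi(z+\sigma v_m)\}\,dz .
\]
This is invariant under $(z,\sigma)\mapsto(z+\sigma v_m,-\sigma)$, a map that also fixes the points with $\sigma=0$. Hence
\begin{equation}\label{eq:rev}
(\zeta_{m-1},\sigma_m)\ \text{ and }\ (\zeta_m,-\sigma_m)\ \text{ have the same law.}
\end{equation}
By induction every $\zeta_m$ is standard Gaussian. With $\mathcal N$ a standard normal variable,
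\begin{equation}\label{eq:accept}
\Prob\{\sigma_m=1\}=\Prob\{\sigma_m=-1\}=\tfrac1{12}\Prob\{|\mathcal N|\ge|v_m|/2\}\ge\tfrac1{20}.
\end{equation}
Thus $y$, observed between sweeps, is a martingale. Sweeps preserve $\sum_iy_i$ and keep $y$ in $[0,1]^n$.

\emph{Termination and cost.} For each pair, at least one of the two nonzero signs sends an entry to $0$ or $1$. A sweep with $n'\ge2$ fractional entries has at least $n'/3$ pairs. By \eqref{eq:accept}, it fixes at least $n'/60$ entries on average. Let $n_b$ be the number of fractional entries at the start of sweep $b+1$, or zero if there is no such sweep. Then $\E n_b\le ne^{-b/60}$, and the number $\tau$ of sweeps satisfies
\[
\E\tau\le\sum_{b\ge0}\min\{1,ne^{-b/60}\}\le60\log n+62 .
\]
Sweep $b+1$ costs $O(qn_b)$, since only the coordinates of $\zeta$ that it uses need to be generated. The expected total cost is therefore $O(nq)$.

The final Bernoulli draw is one more martingale step, so $\E Y=p$. If $\sum_ip_i$ is an integer, a single fractional entry cannot remain, and the sum is preserved.

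\emph{Proof of \eqref{eq:balance}.} During a sweep, $\sum_iy_i\varphi_i$ changes by $\zeta_R-\zeta_0$. Both terms are standard Gaussian, so the change in direction $c$ has second moment at most $4|c|^2$. The final draw contributes at most $|c|^2/4$. By orthogonality of martingale increments, the total variance is at most
\[
\big(4\E\tau+\tfrac14\big)|c|^2\le250(1+\log n)|c|^2 .
\]

\emph{Proof of \eqref{eq:robust}.} The signs within a sweep are dependent. They are controlled by a forward--backward martingale decomposition in the manner of Lyons and Zheng \cite{LZ}. Condition again on the start of the sweep. Call a family of functions $A_m(z,\sigma)$ \emph{odd} if
\[
A_m(z+\sigma v_m,-\sigma)=-A_m(z,\sigma),
\]
which forces $A_m(z,0)=0$. Write $A_m$ also for the random variable $A_m(\zeta_{m-1},\sigma_m)$. Let $\omega$ be the least constant such that
\[
\Big\|\sum_mA_m\Big\|_2\le\omega\Big(\sum_m\|A_m\|_2^2\Big)^{1/2}
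\]
for all square-integrable odd families. The Cauchy--Schwarz inequality gives $\omega\le\sqrt R<\infty$.

Put $\alpha_m(z)=\E[A_m\mid\zeta_{m-1}=z]$. By \eqref{eq:rev}, $\E[A_m\mid\zeta_m]=-\alpha_m(\zeta_m)$. Decompose
\[
2A_m=\big(A_m-\alpha_m(\zeta_{m-1})\big)+\big(A_m+\alpha_m(\zeta_m)\big)+\big(\alpha_m(\zeta_{m-1})-\alpha_m(\zeta_m)\big).
\]
The first terms are martingale differences, and so are orthogonal as $m$ varies. The second terms are also orthogonal: by the Markov property, the $m$th has mean zero given $\zeta_m,\sigma_{m+1},\dots,\sigma_R$, and these variables determine all later terms. Each first or second term has norm at most $\|A_m\|_2$.

The third terms form another odd family, $A_m'(z,\sigma)=\alpha_m(z)-\alpha_m(z+\sigma v_m)$. Since $\Prob\{\sigma_m\ne0\mid\zeta_{m-1}\}\le\frac16$, the conditional Cauchy--Schwarz inequality gives $\|\alpha_m(\zeta_{m-1})\|_2\le6^{-1/2}\|A_m\|_2$. Using \eqref{eq:rev} again,
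\[
\|A_m'\|_2\le2\big\|\alpha_m(\zeta_{m-1})\one\{\sigma_m\ne0\}\big\|_2\le2\cdot6^{-1/2}\|\alpha_m(\zeta_{m-1})\|_2\le\tfrac13\|A_m\|_2 .
\]
It follows that $2\omega\le2+\omega/3$, so $\omega\le6/5$.

Now take $A_m(z,\sigma)=\sigma\delta_m(r_{i_m}-r_{j_m})$, and let $\Delta y$ be the change in $y$ during the sweep. Then
\[
\E\Big|\sum_ir_i\Delta y_i\Big|^2\le\frac{36}{25}\sum_m\delta_m^2(r_{i_m}-r_{j_m})^2\,\E\sigma_m^2\le3\sum_ir_i^2\,\E|\Delta y_i|^2 .
\]
The inequality between the outer terms is trivial for the final draw. Summed over all steps, the expected squared increments of $y_i$ total $\Var[Y_i]=p_i(1-p_i)$. This proves \eqref{eq:robust}. \qed

\subsection{Proof of Theorem \ref{thm:step}}

Each error considered below is the integral of a function against a random finite signed measure. By Fubini's theorem and Minkowski's inequality, an $L^2$ bound for all unit step functions therefore extends to every $g$ after multiplication by $\bn g$.

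\begin{lem}\label{lem:box}
Let $\beta_N=125\cdot2^D\ell^{2D-1}$. Box rounding at $n\le N$ points of $\R^m$, with $1\le m\le D-1$, has expected cost $O(n\ell^m)$ and satisfies
\[
\Var\Big[\sum_ig(z_i)Y_i\Big]\le\beta_N\bn g^2 .
\]
\end{lem}

\begin{proof}
Let $g=\sum_Qc_Q\one_Q$ be a unit step function. The points whose given coordinate lies in an interval have consecutive ranks. A set of consecutive ranks is a disjoint union of at most $2\ell$ dyadic blocks. Hence the points in $Q$ are partitioned by at most $(2\ell)^m$ nonempty rank boxes. Different boxes $Q$ contain different points, so they use different rank boxes.

Assign the coefficient $\ell^{m/2}c_Q$ to each rank box used by $Q$, and zero to the other rank boxes. The resulting vector $c$ satisfies $g(z_i)=\langle c,\varphi_i\rangle$ and $|c|^2\le2^m\ell^{2m}$. By \eqref{eq:balance} and $1+\log n\le\ell$, the variance is at most $250\cdot2^m\ell^{2m+1}\le\beta_N$.

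The ranks are found by sorting. Each of the $\ell^m$ shapes of rank box induces a partition of the points, and each partition other than the coarsest is obtained from a coarser one in $O(n)$ operations by reading one binary digit of a rank. The features thus cost $O(n\ell^m)$, and Lemma \ref{lem:round} gives the same bound for the rounding.
\end{proof}

\emph{Unbiasedness and cost.} The numbers $p_i$ in the resampling step have an integer sum. By Lemma \ref{lem:round}, exactly $N$ copies are made, and $x_i$ has $NW_i$ copies on average. At each halving, a given particle moves right with conditional probability $\frac12$, whatever happened at earlier stages. Its noise vector is therefore uniform given the resampled points. There are $kL+1$ rounding stages, each of expected cost $O(N\ell^{D-1})$.

\emph{The first bound in \eqref{eq:step}.} Put $h(x)=\int F(x,u)\,du$. Because the population is fixed, \eqref{eq:robust} can be applied to $r_i=h(x_i)-\mu(h)$. Since $p_i\le NW_i$,
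\[
\Var\Big[\sum_jh(\hat x_j)\Big]\le3N\Var_\mu[h].
\]

During mutation, consider for each $j$ the average of $F(\hat x_j,\cdot)$ over the part of $u_j$ that has not yet been generated. This is a martingale that starts at $h(\hat x_j)$ and ends at $F(\hat x_j,u_j)$. At a halving its increment is $(Y_j-\frac12)r_j$, with $r_j$ known beforehand. By \eqref{eq:robust} and independence of the groups, the conditional variance of the sum of these increments is at most three times the sum of their conditional variances. At the uniform draws the increments are conditionally independent, so the same inequality holds. Summing over the stages gives
\[
\Var\Big[\sum_jF(\hat x_j,u_j)\Bigm|\hat x_1,\dots,\hat x_N\Big]\le3\sum_j\Var_\lambda[F(\hat x_j,\cdot)].
\]
Take expectations and add the resampling variance. By the law of total variance, the result is at most $3N\Var_{\mu\otimes\lambda}[F]$.

\emph{The second bound in \eqref{eq:step}.} First consider the generation of one noise coordinate, conditionally on the points $z_j\in\R^m$. Let
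\[
g(z,u)=\sum_Qc_Q\one_{A_Q}(z)\one_{J_Q}(u)
\]
be a unit step function on $\R^m\times\R$, where $Q=A_Q\times J_Q$. For a dyadic interval $I$, let $g^I$ retain only the terms for which $J_Q$ has an endpoint in the interior of $I$. Let $c(I)^2$ be the sum of their squared coefficients. Then $g-g^I$ is almost everywhere constant in $u$ on $I$. For each fixed $u$, the function $g^I(\cdot,u)$ has box norm at most $c(I)$. Since an interval has two endpoints,
\begin{equation}\label{eq:ends}
\sum_{|I|=2^{-r}}c(I)^2\le2\qquad\text{for every }r .
\end{equation}

Track the martingale $\sum_j|I_j|^{-1}\int_{I_j}g(z_j,u)\,du$. When the group with interval $I$ is halved, it contributes
\[
\sum_{j:\,I_j=I}\big(Y_j-\tfrac12\big)\Delta_I(z_j),
\]
where $\Delta_I(z)$ is the average of $g^I(z,\cdot)$ over the right half of $I$ minus its average over the left half. Each average has box norm at most $c(I)$, so $\bn{\Delta_I}\le2c(I)$. The groups are rounded independently. By Lemma \ref{lem:box} and \eqref{eq:ends}, one halving stage has conditional variance at most $8\beta_N$.

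The final uniform draws have conditional variance at most $\sum_jc(I_j)^2$. Each $I_j$ is uniform among the $2^L\ge N$ intervals of length $2^{-L}$, so this sum has expectation at most $2$. Altogether,
\begin{equation}\label{eq:coord}
\E\Big|\sum_j\Big(g(z_j,u_j^b)-\int_0^1g(z_j,u)\,du\Big)\Big|^2\le(8L\beta_N+2)\bn g^2,
\end{equation}
first for unit step functions and then for all $g$.

Now let $F$ be a unit step function on $\R^D$, and let $F^{(b)}$ be its average over $u^{b+1},\dots,u^k$. Sections of a unit step function are unit step functions, so $\bn{F^{(b)}}\le1$. The error $N(S-\mu\otimes\lambda)(F)$ is a sum of $k+1$ orthogonal terms: the resampling error for $F^{(0)}$, and the errors in \eqref{eq:coord} for $g=F^{(1)},\dots,F^{(k)}$. Its variance is therefore at most
\[
\beta_N+k(8L\beta_N+2)\le1200\,k\,2^D\ell^{2D}=\Lambda_N^2 .
\]
This completes the proof. \qed

\subsection{Proofs of Theorems \ref{thm:smooth}, \ref{thm:moment}, and \ref{thm:long}}

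The first proof uses a standard sparse grid expansion. A \emph{mixed difference} of $F$ in a set $A$ of coordinates, with steps $(\delta_b)_{b\in A}$, is obtained by taking one first difference in each of those coordinates. For $A=\emptyset$ it is a value of $F$.

\begin{lem}\label{lem:sparse}
Let $0<\alpha\le\frac12$. Suppose that every mixed difference of $F\colon[0,1]^D\to\R$ is at most $\prod_{b\in A}|\delta_b|^\alpha$ in absolute value. Then there is a finite linear combination $g$ of unit step functions, all supported in the cube, whose coefficients have absolute sum at most $C\ell^DN^{1/2-\alpha}$ and for which
\[
\sup_{[0,1]^D}|F-g|\le C\ell^DN^{-\alpha}.
\]
The constant depends only on $D$ and $\alpha$.
\end{lem}

\begin{proof}
Let the operator $P_j^b$ replace the argument $z^b$ by $2^{-j}\lfloor2^jz^b\rfloor$, and set $P_{-1}^b=0$. For a multi-index $j\ge0$, put
\[
F_{[j]}=\prod_{b=1}^D\big(P^b_{j_b}-P^b_{j_b-1}\big)F .
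\]
This is a mixed difference in the coordinates with $j_b\ge1$, with steps at most $2^{-j_b}$. Hence $|F_{[j]}|\le2^{-\alpha|j|}$, where $|j|=\sum_bj_b$. It is constant on each of at most $2^{D+|j|}$ boxes that partition the cube. It is therefore a unit step function times a factor of at most $2^{D/2}2^{(1/2-\alpha)|j|}$.

By telescoping and continuity, $F=\sum_jF_{[j]}$. Take $g=\sum_{|j|\le L}F_{[j]}$, which has at most $\ell^D$ terms. The remainder is at most $\sum_{n>L}(n+1)^{D-1}2^{-\alpha n}$. Since $N\le2^L\le2N$, both bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The constants $C$ and $\gamma$ may change from line to line. The class of $C^s$ functions whose derivatives up to order $s$ grow polynomially is closed under products and compositions. Since $\eta_t$ has all moments, the class is also closed under averaging over $\eta_t$. Backward induction in \eqref{eq:back} shows that
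\[
F_t(x,u)=\tilde F_t(x,q_t(u)),
\]
with $\tilde F_t=\psi_t\circ\Psi_t$ in this class.

Polynomial growth bounds $|X_{t-1}|$ by a polynomial in $\max_{r<t}|\eta_r|$. By the exponential moment condition, there is a radius $1\le R\le C\ell^\gamma$ such that
\begin{equation}\label{eq:tail}
\Prob\{(X_{t-1},\eta_t)\notin[-R,R]^D\}\le CN^{-2}.
\end{equation}
After this cube is rescaled to $[0,1]^D$, the function $\tilde F_t$ has $C^s$ norm at most $C\ell^\gamma$.

Put $\alpha=\min\{\frac12,s/D\}$. Consider a mixed difference in $n\ge1$ coordinates, and let $n'=\min\{n,s\}$. Bound the $n'$ differences with the smallest steps by derivatives, and the other differences by the triangle inequality. The result is at most
\[
C\ell^\gamma\Big(\prod_b|\delta_b|\Big)^{n'/n}\le C\ell^\gamma\prod_b|\delta_b|^\alpha,
\]
because $n'/n\ge\alpha$ and the steps are at most one. Lemma \ref{lem:sparse} therefore gives an approximation $\tilde g_t$ of $\tilde F_t$ on $[-R,R]^D$, which vanishes outside that cube.

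Set $g_t(x,u)=\tilde g_t(x,q_t(u))$. Preimages of disjoint boxes under a coordinatewise monotone map are disjoint boxes, so
\[
\bn{g_t}\le C\ell^\gamma N^{1/2-\alpha}.
\]
The measure $\Gamma_t$ is at most $B_t$ times the law of $(X_{t-1},U_t)$, and $\tilde F_t(X_{t-1},\eta_t)$ has a finite fourth moment. By \eqref{eq:tail} and the Cauchy--Schwarz inequality,
\[
\Gamma_t(|F_t-g_t|^2)\le C\ell^\gamma N^{-2\alpha}+CN^{-1}.
\]
Theorem \ref{thm:smc}(b) now gives $\Var[\hat Z]\le C\ell^\gamma N^{-1-2\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
The direction required in step 4 exists, since $K+1$ weights are subject to $K$ linear constraints. Constants are among the preserved polynomials, so the direction has entries of both signs and the weight of the group is unchanged. Halving does not change the measure represented by the cell particles. Step 4 and the final draws preserve it in conditional mean. The rule is therefore unbiased.

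Suppose all weights are at most $1/N$ when the groups are formed, as they are initially. Then each group has weight at most $2/N$. There are at most $N$ closed groups, and at most one other group in each of at most $2^{JD}\le N$ bins. After step 4 there are at most $2KN$ particles, each of weight at most $2/N$. The next halving restores the bound $1/N$. Each move in step 4 removes a particle in $O(1)$ operations, and the moments of a cell particle are explicit. Each round thus costs $O(N)$, and there are $ksJ+1=O(\log N)$ rounds.

For the variance, assume $\|F\|_{C^s}\le1$ and consider one group. If $r\ge kJ$, its particles are supported in one cube of side $2^{-J}$. On this cube, $F$ is within $C2^{-sJ}$ of a Taylor polynomial of degree less than $s$. If $r<kJ$, its particles share a cell, and the same Taylor approximation applies to the average of $F(x,\cdot)$ over that cell, as a function of $x$. In either case, step 4 changes the integral of $F$ by at most $2C2^{-sJ}$ times the weight of the group.

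The squared group weights sum to at most $2/N$, and the changes in different groups are conditionally independent and centered. Each round therefore contributes variance $O(N^{-1}2^{-2sJ})$. The final cells have side $2^{-sJ}$, and $F$ is Lipschitz, so the final draws contribute the same order. Since $2^J>N^{1/D}/2$, summing over the rounds proves the one-step bound.

If the model is of class $C^s$, then so is each $F_t$. The last assertion follows from Theorem \ref{thm:smc}(a), equation \eqref{eq:condvar}, and $\bar w_{t-1}\le B_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:long}]
The argument adapts the stability method of \cite{DG} to a general sampling rule. Fix $T$, and use superscripts $f$ and $1$ to show the test function in \eqref{eq:back}. Put $\rho_t=\psi_t^f/\psi_t^1$, so that $\rho_T=f$. For $t<T$,
\[
\rho_t(x)=\frac{\int m_{t+1}(x,y)\psi_{t+1}^1(y)\rho_{t+1}(y)\,\nu_{t+1}(dy)}{\int m_{t+1}(x,y)\psi_{t+1}^1(y)\,\nu_{t+1}(dy)} .
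\]
This is an average of $\rho_{t+1}$ under a probability measure that dominates $\kappa^{-2}$ times a probability measure independent of $x$. Hence
\begin{equation}\label{eq:osc}
\osc\rho_t\le(1-\kappa^{-2})^{T-t}\osc f .
\end{equation}

Define $R_t=S_t(F_t^f)/S_t(F_t^1)$ for $0\le t\le T$, and $R_{-1}=\pi_T(f)$. Then $R_T=\hat\pi_T(f)$, and by Definition \ref{def:smc},
\begin{equation}\label{eq:ratio}
R_{t-1}=\frac{(\mu_{t-1}\otimes\lambda)(F_t^f)}{(\mu_{t-1}\otimes\lambda)(F_t^1)} .
\end{equation}
For $t<T$,
\begin{equation}\label{eq:mixture}
F_t^f=\int H_{t,y}\,\psi_{t+1}^1(y)\rho_{t+1}(y)\,\nu_{t+1}(dy),\qquad
F_t^1=\int H_{t,y}\,\psi_{t+1}^1(y)\,\nu_{t+1}(dy).
\end{equation}
In particular, $F_t^1\ge\kappa^{-2}\nu_{t+1}(\psi_{t+1}^1)$, and $R_{t-1}$ is a weighted average of values of $\rho_{t+1}$.

By \eqref{eq:ratio}, $S_t(F_t^f-R_{t-1}F_t^1)$ has conditional mean zero. By \eqref{eq:mixture} and Minkowski's inequality, its conditional $L^2$ norm is at most $\varepsilon\,\nu_{t+1}(\psi_{t+1}^1)\osc\rho_{t+1}$. Dividing by $S_t(F_t^1)$ gives
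\[
\|R_t-R_{t-1}\|_2\le\kappa^2\varepsilon\osc\rho_{t+1},\qquad 0\le t<T .
\]
At the last step, $F_T^1=1$ and $F_T^f=f\circ\Phi_T$, so $\|R_T-R_{T-1}\|_2\le\varepsilon$. Summing these bounds with \eqref{eq:osc} proves the first claim.

For the second claim, use the martingale of Section \ref{sec:mart} with test function $1$. The ratio
\[
\frac{M_t}{M_{t-1}}=\frac{S_t(F_t^1)}{(\mu_{t-1}\otimes\lambda)(F_t^1)}
\]
has conditional mean one. For $t<T$, \eqref{eq:mixture} and Minkowski's inequality bound its conditional variance by $\kappa^4\varepsilon^2$. For $t=T$, the ratio equals one. Therefore $\E M_T^2\le(1+\kappa^4\varepsilon^2)^TZ(1)^2$.

The stated values of $\varepsilon$ follow from Theorems \ref{thm:step} and \ref{thm:moment}.
\end{proof}

\end{document}
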